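\documentclass[12pt]{amsart}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amscd,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\A}{\mathbf{A}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\DM}{\operatorname{\mathbf{DM}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eff}{{\operatorname{eff}}}
\newcommand{\tr}{{\operatorname{tr}}}
\newcommand{\et}{{\operatorname{\acute{e}t}}}
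\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\iso}{\xrightarrow{\sim}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rques}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Bijectivity of norm maps]{On the bijectivity of the norm map for zero-cycles with coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be a smooth compactification of a homogeneous space of a connected linear group over a field $F$ of characteristic $0$. Izquierdo and Lucchini Arteche showed that the norm map $A_0(X,K_q)\to K_q^M(F)$ is onto when $\cd F\le q+1$. We prove that it is bijective, for arbitrary stabilisers, and extend this to fibrations over any base. The main tool is a general vanishing theorem: if an effective motive vanishes at all fields of cohomological dimension $\le d$, its $q$-th Tate twist vanishes at all fields of cohomological dimension $\le d+q$.
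\end{abstract}
\subjclass[2020]{14C25, 14F42, 14M17, 12G10}
\keywords{Zero-cycles, cohomological dimension, homogeneous spaces}
\maketitle

\tableofcontents

\section{Introduction}

\subsection{The norm map} For a smooth projective variety $X$ over a field $F$, the group of zero-cycles with coefficients in Milnor $K$-theory is
\[A_0(X,K_q)=\Coker\Big(\bigoplus_{x\in X_{(1)}}K^M_{q+1}(F(x))\to \bigoplus_{x\in X_{(0)}}K^M_q(F(x))\Big).\]
It comes with a norm map
\begin{equation}\label{eqN}
N_q:A_0(X,K_q)\to K_q^M(F),
\end{equation}
which for $q=0$ is the degree on $CH_0(X)$.

Kato and Kuzumaki \cite{kk} proposed to characterise the cohomological dimension of $F$ by the surjectivity of such norms for hypersurfaces of small degree. This fails in general \cite{merk,ctm}. Izquierdo and Lucchini Arteche showed that it works with homogeneous spaces instead: $\cd F\le q+1$ if and only if the norm is onto for all homogeneous spaces of connected linear groups over all finite extensions of $F$ \cite{ila1}. They later found a transfer principle which deduces statements of this kind from the case $q=0$ \cite{ila2}.

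Much less is known about the kernel of \eqref{eqN}. For $q=1$ it is $SK_1(A)$ when $X$ is the Severi-Brauer variety of an algebra $A$ \cite{ms92}, and it is related to $R$-equivalence on spinor groups when $X$ is a quadric \cite{cm}. For $q=0$, its vanishing for rationally connected varieties over fields of dimension $1$ is among the questions discussed by Colliot-Thélène in \cite{ct}. It is classical for rational surfaces \cite{ct83} and for homogeneous spaces with connected stabilisers. For the range $q\ge\cd F$, see \cite{hs}.

This leaves the question whether \eqref{eqN} is injective under the hypotheses of \cite{ila1}. As far as we know it was open for tori when $q>0$, and for finite stabilisers already when $q=0$. We answer it in characteristic $0$.

\begin{thm}\label{t1} Let $F$ be a field of characteristic $0$, and let $q\ge 0$ be such that $\cd F\le q+1$.\\
a) Let $X$ be a smooth projective $F$-variety birational to a homogeneous space of a connected linear group, with arbitrary stabilisers. Then \eqref{eqN} is an isomorphism.\\
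b) Let $f:X\to Y$ be a dominant morphism of smooth projective connected $F$-varieties whose generic fibre is as in a). Then $f_*:A_0(X,K_q)\to A_0(Y,K_q)$ is an isomorphism.
\end{thm}

For example, let $X$ be a smooth compactification of $GL_n/H$, with $H$ any finite group. Then $CH_0(X)=\Z$ over $\Q^{\rm ab}$, and $A_0(X,K_1)=F^*$ if $F$ is a $p$-adic field or a totally imaginary number field.

\subsection{Tate twists and cohomological dimension} The proof has two parts, and neither involves algebraic groups. Fix a prime $l$, put $\Lambda=\Z_{(l)}$, and let $k$ be a field of characteristic $0$.

1) Let $\DM^\eff(k)$ be Voevodsky's (unbounded) category of effective motives with coefficients $\Lambda$. For $M\in\DM^\eff(k)$ and an extension $F/k$, put $H_i(F,M)=\Hom(\Lambda[i],M_F)$.

\begin{thm}\label{t2} Let $d\ge 0$ and $M\in \DM^\eff(k)$. Suppose that $H_*(F,M)=0$ for all extensions $F/k$ with $\cd_l F\le d$. Then $H_*(F,M(q))=0$ for all $q\ge 0$ and all extensions $F/k$ with $\cd_l F\le d+q$.
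\end{thm}

The surjectivity of norm maps only involves the lowest homology group of a twisted sheaf. Injectivity involves the next one, and we reach it by treating all degrees together.

Call a morphism $f:X\to Y$ of smooth projective $k$-varieties a \emph{$d$-equivalence} if $CH_0(X_F)\otimes\Lambda\to CH_0(Y_F)\otimes\Lambda$ is bijective for all $F/k$ with $\cd_l F\le d$. Call $X$ \emph{$d$-trivial} if $X\to\Spec k$ is a $d$-equivalence.

\begin{cor}\label{c1} Let $d,q\ge 0$. A morphism $f:X\to Y$ is a $d$-equivalence if and only if
\[A_0(X_F,K_q)\otimes\Lambda\to A_0(Y_F,K_q)\otimes\Lambda\]
is bijective for all $F/k$ with $\cd_l F\le d+q$. The same equivalence holds with surjectivity in place of bijectivity on both sides.
\end{cor}

The statement on surjectivity, for $Y=\Spec k$, is a form of the transfer principle of \cite{ila2}.

2) Injectivity for $q=1$, applied over fields of Laurent series, controls the degenerate fibres of a fibration. This gives:

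\begin{thm}\label{t3} Let $d\ge 1$. A dominant morphism of smooth projective connected $k$-varieties whose generic fibre is $d$-trivial is a $d$-equivalence.
\end{thm}

Theorem \ref{t1} follows by dévissage on the stabiliser. Its range is optimal. For Severi-Brauer varieties, Suslin's conjecture \cite{suslin} predicts that $N_1$ is still injective when $\cd F=3$; we do not prove this (see Remarks \ref{r1}).

\subsection{Contents} Section \ref{s2} collects preliminaries. Section \ref{s3} proves Theorem \ref{t2} for $d=0$, by comparison with étale motivic cohomology. Section \ref{s4} proves it for the motives attached to a symbol and to a family of symbols, and Section \ref{s5} reduces the general case to these. Theorems \ref{t3} and \ref{t1} are proved in Sections \ref{s6} and \ref{s7}. Section \ref{s8} gives applications to simply connected groups and to Kato homology, and describes the limits of the results.

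\subsection{Notation} All fields have characteristic $0$. From now on, cycle groups and Milnor $K$-groups are tensored with $\Lambda$. A field is \emph{$l$-special} if its absolute Galois group is a pro-$l$-group. A proper scheme is \emph{isotropic} over a field $E$ if it has a closed point of degree prime to $l$ over $E$. We use without comment that $\cd_l E\le \cd_l F+j$ if $E/F$ has transcendence degree $j$, and that $\cd_l F((t))\le \cd_l F+1$ \cite[II.4]{serre}.

\section{Some general facts}\label{s2}

\subsection{Sheaves} Our references are \cite{voetri,mvw,cd}. A \emph{sheaf} means a homotopy invariant Nisnevich sheaf of $\Lambda$-modules with transfers. Sheaves form the heart of the homotopy $t$-structure on $\DM^\eff(k)$, whose homology functors we denote by $h_i$. A motive $M$ is \emph{connective} if $h_i(M)=0$ for $i<0$. Tensor products of connective motives are connective. We write $M\tw{q}=M(q)[q]$, which is connective if $M$ is.

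A sheaf $\sF$ is evaluated on a field $F/k$ by taking the colimit over the smooth $k$-subalgebras of $F$. This is an exact functor, and $H_i(F,M)=h_i(M)(F)$. We shall use the following facts.

\begin{itemize}
\item[(S1)] For $U$ smooth and connected, $\sF(U)\to \sF(k(U))$ is injective. By transfers, so is $\sF(F)\to\sF(F')$ if $F'/F$ is algebraic of degree prime to $l$.
\item[(S2)] The contraction $M_{-1}=\uHom(\Lambda\tw{1},M)$ is $t$-exact. The group $\sF_{-1}(F)$ is a direct summand of $\sF(\G_{m,F})$, hence embeds in $\sF(F(t))$. By cancellation \cite{voecan}, $M\iso (M\tw{1})_{-1}$.
\item[(S3)] A sheaf is \emph{birational} if $\sF_{-1}=0$. The Gersten resolution then gives $\sF(U)=\sF(k(U))$. Following \cite{hk,ks}, define $\nu M$ by the exact triangle
\[M_{-1}\tw{1}\to M\to \nu M\xrightarrow{+1}.\]
By (S2), $(\nu M)_{-1}=0$, so the sheaves $h_i(\nu M)$ are birational.
\item[(S4)] For $X$ smooth and projective, put $h_0(X)=h_0(M(X))$. Duality and the connectivity of $M(X)$ give
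\[A_0(X_F,K_q)=H_0(F,M(X)\tw{q})=H_0(F,h_0(X)\tw{q}).\]
\end{itemize}

Let $\sN_d$ (resp. $\sG_d$) be the class of motives which satisfy the hypothesis (resp. the conclusion) of Theorem \ref{t2}. These are localising subcategories, and we have to prove that the inclusion $\sG_d\subseteq\sN_d$ is an equality.

A motive lies in $\sN_d$ if and only if all its homology sheaves do. The sheaves in $\sN_d$ are stable under subquotients. By (S1), membership of $\sN_d$ can be tested on $l$-special fields. Finally, for $d\ge 1$, (S2) and the definitions give
\begin{equation}\label{eqshift}
M\in\sN_d\Rightarrow M_{-1}\in \sN_{d-1},\qquad M\in\sG_{d-1}\Rightarrow M\tw{1}\in\sG_d.
\end{equation}

\subsection{\v Cech complexes} Let $V\to U$ be a projective morphism of quasi-projective schemes over a field $F$. For $r\in\Z$, let $z_r(-,*)$ be Bloch's cycle complex, indexed by dimension \cite{bl86}. We write $\tilde z_r(V/U)$ for the total complex of
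\[\dots\to z_r(V\times_U V,*)\to z_r(V,*)\to z_r(U,*),\]
where the maps are alternating sums of push-forwards. If $U$ is projective, we write $N(V/U)$ for the motive defined by the complex
\[\dots\to \Lambda_\tr(V\times_U V)\to \Lambda_\tr(V)\to \Lambda_\tr(U),\]
with $\Lambda_\tr(U)$ in degree $0$. It is connective. If $U$ and $V$ are smooth, then
\begin{equation}\label{eqh0}
h_0(N(V/U))=\Coker(h_0(V)\to h_0(U)).
\end{equation}

For a projective scheme $Z$, possibly singular, one has $M(Z)(q)[2q]\simeq M^c(Z\times\A^q)$, and there are quasi-isomorphisms
\[C_*z_{\rm equi}(Z\times \A^q,0)(F)\to z_0(Z\times\A^q,*)\leftarrow z_{-q}(Z,*)\]
\cite[\S\S 4.1 and 4.2]{voetri}. All of these come from maps of complexes which commute with push-forward in $Z$. Hence
\begin{equation}\label{eqbloch}
H_*(F,N(V/U)(q)[2q])\simeq H_*(\tilde z_{-q}(V/U))\qquad (q\ge 0).
\end{equation}

\begin{lemma}\label{l1} a) Suppose that for every point $u\in U$ the complex $\tilde z_{r-j}(V_u/u)$, formed over the field $F(u)$, is acyclic, where $j=\dim\overline{\{u\}}$. Then $\tilde z_r(V/U)$ is acyclic.\\
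b) If $U=\Spec F$ and $V$ is isotropic, then $\tilde z_r(V/U)$ is acyclic for all $r$.
\end{lemma}

\begin{proof} a) We use Noetherian induction on $U$. Let $u$ be a generic point of $U$, and let $T$ be a closed subset not containing $u$. Localisation \cite{bl94} gives an exact triangle
\[\tilde z_r(V_T/T)\to \tilde z_r(V/U)\to \tilde z_r(V_{U-T}/(U-T))\xrightarrow{+1}.\]
The first term is acyclic by induction. The colimit of the third term over all $T$ is $\tilde z_{r-j}(V_u/u)$, which is acyclic by hypothesis.

b) Choose $E/F$ finite of degree prime to $l$ with $V(E)\ne\emptyset$. Our complex is a retract of the corresponding complex over $E$, and a rational point gives a contracting homotopy of the latter.
\end{proof}

\subsection{Symbols} Let $d\ge 1$, let $K$ be a field containing $\mu_l$, and let $s\in K^M_{d+1}(K)/l$ be a symbol. A \emph{generic splitting variety} for $s$ is a smooth projective geometrically connected $K$-variety $Y$ such that, for every extension $E/K$, $Y$ is isotropic over $E$ if and only if $s_E=0$. This property is stable under field extensions. Rost's norm varieties provide a generic splitting variety for every nonzero symbol \cite{sj}.

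The next lemma is Merkurjev's tower construction \cite{merk}.

\begin{lemma}\label{l2} Let $\sF$ be a nonzero sheaf in $\sN_d$. There exist a finitely generated extension $K$ of $k(\mu_l)$, a generic splitting variety $Y$ for a symbol in $K^M_{d+1}(K)/l$, and a nonzero $x\in\sF(K)$ whose image in $\sF(K(Y))$ is $0$.
\end{lemma}

\begin{proof} Suppose not. Let $E$ be any extension of $k(\mu_l)$ and $s$ a nonzero symbol of length $d+1$ over $E$. Define $s$ over a finitely generated subextension, and choose a generic splitting variety $Y$ there. Passing to the colimit over larger finitely generated subextensions, we see that $\sF(E)\to\sF(E(Y))$ is injective.

Start from any $E$ containing $k(\mu_l)$. Kill all its symbols by a transfinite succession of such extensions, then take a maximal algebraic extension of degree prime to $l$, and repeat countably many times. We obtain an $l$-special field $F$ with $K^M_{d+1}(F)/l=0$, such that $\sF(E)\to\sF(F)$ is injective. By the norm residue theorem \cite{voe11}, $H^{d+1}(F,\Z/l)=0$, so $\cd_l F\le d$. Thus $\sF(E)=0$. By (S1), $\sF=0$, a contradiction.
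\end{proof}

\begin{lemma}\label{l3} Let $U$ be a smooth connected $k$-variety. Let $V\to U$ be a projective morphism whose generic fibre is a generic splitting variety for a symbol $s$ of length $d+1$. For every $u\in U$, there is a symbol $s_u\in K^M_{d+1}(k(u))/l$ such that $V_u$ is isotropic over every extension of $k(u)$ which kills $s_u$.
\end{lemma}

\begin{proof} Put $\kappa=k(u)$ and choose an isomorphism $\hat\sO_{U,u}\simeq\kappa[[t_1,\dots,t_c]]$. It embeds $k(U)$ in $\kappa((t_1))\cdots((t_c))$, whose henselian valuation ring of rank $c$ dominates $\sO_{U,u}$. Write $s=\{a_0,\dots,a_d\}$. Each $a_i$ is the product of a constant $\bar a_i\in\kappa^*$, a monomial in the $t_j$ and a principal unit. Principal units are $l$-th powers. Put $s_u=\{\bar a_0,\dots,\bar a_d\}$.

If $E/\kappa$ kills $s_u$, then $E'=E((t_1^{1/l}))\cdots((t_c^{1/l}))$ kills $s$. So the generic fibre of $V$ has a point over an extension $L/E'$ of degree prime to $l$. By properness, this point specialises to a point of $V_u$ over the residue field of $L$, whose degree over $E$ divides $[L:E']$.
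\end{proof}

\section{\'Etale motivic cohomology: the case $d=0$}\label{s3}

Let $\sH^j$ be the Zariski sheaf associated to $H^j_\et(-,\mu_l^{\otimes j})$, and let $\alpha$ be the projection from the étale to the Zariski site. The Beilinson-Lichtenbaum conjecture, proved in \cite{voe11}, states that
\begin{equation}\label{eqBL}
\Z/l(w)\simeq\tau_{\le w}R\alpha_*\mu_l^{\otimes w}.
\end{equation}

\begin{prop}\label{p0} We have $\sN_0=\sG_0$.
\end{prop}

\begin{proof} Let $\cd_l F\le q$. Étale sheafification modulo $l$ is a monoidal functor
\[a:\DM^\eff(F)\to \DM^\eff_\et(F,\Z/l)\simeq D(F_\et,\Z/l)\]
which commutes with direct sums. By rigidity, the geometric stalk of $a(M)$ has homology $H_*(\bar F,M/l)$ \cite[Lect. 7 and 9]{mvw}, \cite{cdet}. We claim that
\begin{equation}\label{eqet}
H_i(F,M(q)/l)\to H^{-i}_\et(F,a(M)(q))
\end{equation}
is bijective for every effective $M$.

Both sides commute with direct sums, since $\cd_l F$ is finite. So we may take $M=M(X)$, with $X$ smooth, projective and connected of dimension $n$. By duality, \eqref{eqet} becomes
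\[H^{2n-i}(X,\Z/l(n+q))\to H^{2n-i}_\et(X,\mu_l^{\otimes (n+q)}).\]
For $j>n+q$ the sheaf $R^j\alpha_*\mu_l^{\otimes(n+q)}$ is zero on $X$, because its sections inject into the generic stalk and $\cd_l F(X)\le n+q$. The claim now follows from \eqref{eqBL}.

If $M\in\sN_0$, then $a(M_F)=0$, so $H_*(F,M(q)/l)=0$. The sheaves $h_i(M)$ vanish on algebraically closed fields, hence are torsion by transfers. Thus $M(q)\otimes\Q=0$ as well, and $H_*(F,M(q))=0$.
\end{proof}

\section{The motive of a symbol}\label{s4}

In this section $d\ge 1$.

\subsection{Over a field} For $l=2$, the computation below is essentially Vishik's computation of the endomorphisms of the reduced \v Cech motive of a Pfister quadric \cite{vishik}.

\begin{prop}\label{p1} Let $F$ contain $\mu_l$, and let $Y$ be a generic splitting variety for a symbol $s\in K^M_{d+1}(F)/l$. If $q\ge 0$ and $\cd_l F\le d+q$, then $H_*(F,N(Y/F)(q))=0$.
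\end{prop}

\begin{proof} By (S1) we may assume $F$ to be $l$-special, and by Lemma \ref{l1} b) that $s\ne 0$. Put $\tilde\sX=N(Y/F)$. There is an exact triangle $\sX\to\Lambda\to\tilde\sX$, where $\sX$ is the motive of the \v Cech nerve of $Y$, and $M(Y)\otimes\tilde\sX=0$. With coefficients $\Lambda$, the motive $\sX$ only depends on $s$, so we may take for $Y$ a norm variety. We work in the closed tensor category $\DM(F)$, in which $\Lambda(1)$ is invertible, and proceed in four steps.

1) We recall two known results; both are also presented in the appendix on Rost motives of \cite{km}. Put $b=(l^d-1)/(l-1)$ and $e=(l-1)b=\dim Y$. By \cite[\S 5]{voe11}, there are a direct summand $R$ of $M(Y)$, a motive $S$, and exact triangles
\begin{equation}\label{eqrost}
\begin{gathered}
S(b)[2b]\to R\to\sX\to S(b)[2b+1],\\
\sX(e)[2e]\to R\to S\to \sX(e)[2e+1].
\end{gathered}
\end{equation}

The motivic cohomology ring of $\sX$ was computed by Merkurjev and Suslin \cite[Th. 1.15 and 2.1]{ms10}. One has
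\[H^{*,*}(\sX)=H^{*,*}(F)\oplus H^+,\qquad H^+=\bigoplus_{i>j}H^{i,j}(\sX).\]
Let $K^s_*$ be the quotient of $K_*^M(F)/l$ by the annihilator of $s$. Then $H^+$ is a free $K^s_*$-module with basis
\[\gamma^m Q^\epsilon(\delta),\qquad m\ge 0,\quad \epsilon\in\{0,1\}^d.\]
Here $\delta\in H^{d+2,d}(\sX)$, $Q^\epsilon=Q_1^{\epsilon_1}\cdots Q_d^{\epsilon_d}$, the Milnor operation $Q_i$ has bidegree $(2l^i-1,l^i-1)$, and
\[\gamma=Q_1\cdots Q_d(\delta)\in H^{2lb+2,lb}(\sX).\]

The weight of $Q^\epsilon(\delta)$ lies between $d$ and $lb$. Let $x\in K^s_r$. If $x\gamma^mQ^\epsilon(\delta)$ has weight $lb$, then $m=0$, and its degree minus twice its weight is $2-d+|\epsilon|-r$. This equals $2$ only if $|\epsilon|=d$ and $r=0$. Hence
\begin{equation}\label{eqgamma}
H^{2lb+2,lb}(\sX)=(\Z/l)\gamma.
\end{equation}

2) For $P\in\DM(F)$, write $P^{i,j}=\Hom(\Lambda,P(j)[i])$. We have to show that $\tilde\sX^{*,q}=0$. Let $P^\vee=\uHom(P,\Lambda)$, so that $(\sX^\vee)^{*,*}=H^{*,*}(\sX)$, and put $T=\tilde\sX\otimes\sX^\vee$. The map $\Lambda\to\sX^\vee$ gives a morphism of exact triangles
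\begin{equation}\label{eqtate}
\begin{CD}
\sX@>>>\Lambda@>>>\tilde\sX\\
@VVV@VVV@VVV\\
\sX\otimes\sX^\vee@>>>\sX^\vee@>>>T.
\end{CD}
\end{equation}

The motive $M(Y)$ is dualisable and its dual is a twist of it. Therefore
\[M(Y)\otimes\tilde\sX^\vee=(M(Y)^\vee\otimes\tilde\sX)^\vee=0.\]
Since $\sX$ is built from the positive tensor powers of $M(Y)$, we get $\sX\otimes\tilde\sX^\vee=0$. So the left vertical map of \eqref{eqtate} is an isomorphism. As $H^{*,*}(F)\to H^{*,*}(\sX)$ is injective, the resulting Mayer-Vietoris sequence reads
\[0\to H^{*,*}(F)\to H^{*,*}(\sX)\oplus\tilde\sX^{*,*}\to T^{*,*}\to 0.\]
In other words,
\begin{equation}\label{eqsplit}
H^+\oplus\tilde\sX^{*,*}\iso T^{*,*}.
\end{equation}

3) Composing the two boundary maps of \eqref{eqrost}, we get a morphism
\[g:\sX\to\sX(lb)[2lb+2]\]
whose fibre is an extension of $R(b)[2b+1]$ by $R$. Duality for the powers of $Y$ shows that $\Hom(\sX,\tilde\sX(j)[i])=0$ for all $i,j$. Hence $g$ is multiplication by a class $\gamma'\in H^{2lb+2,lb}(\sX)$.

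Let $g$ act on the bottom row of \eqref{eqtate} through the factor $\sX^\vee$. It acts invertibly on $T$, because $\tilde\sX\otimes R^\vee=0$. It acts locally nilpotently on $(\sX\otimes\sX^\vee)^{*,*}=\sX^{*,*}$, because $\sX$ is connective and so $\sX^{i,j}=0$ for $i>j\ge 0$. Consequently
\[H^{*,*}(\sX)[\gamma'^{-1}]\iso T^{*,*}.\]
By \eqref{eqsplit}, $T^{*,*}\neq 0$, so $\gamma'\ne 0$. By \eqref{eqgamma}, $\gamma'$ is then a unit multiple of $\gamma$. Every homogeneous element of $H^{*,*}(\sX)$ is sent into $H^+$ by a power of $\gamma$. So \eqref{eqsplit} gives
\[\tilde\sX^{*,*}\simeq H^+[\gamma^{-1}]/H^+.\]

4) Thus $\tilde\sX^{*,*}$ is spanned by the elements $x\gamma^{-m}Q^\epsilon(\delta)$ with $m\ge 1$ and $x\in K^s_r$. The factor $\gamma^{-m}Q^\epsilon(\delta)$ has weight $\le 0$, so in weight $q$ we must have $r\ge q$. But multiplication by $s$ embeds $K^s_r$ in $H^{d+1+r}(F,\Z/l)$, which is $0$ for $r\ge q$.
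\end{proof}

\subsection{In families}

\begin{lemma}\label{l4} Let $E$ contain $\mu_l$, let $s\in K^M_{d+1}(E)/l$ be a symbol, and let $W$ be a projective $E$-scheme which is isotropic over every extension killing $s$. If $q\ge 0$ and $\cd_l E\le d+q$, then $\tilde z_{-q}(W/E)$ is acyclic.
\end{lemma}

\begin{proof} If $s=0$, apply Lemma \ref{l1} b). Otherwise, choose a generic splitting variety $Y$ for $s$, and consider the triple complex
\[z_{-q}(W^i\times Y^m,*),\qquad i,m\ge 0.\]

For fixed $i$ we get $\tilde z_{-q}(W^i\times Y/W^i)$. A point of $W^i$ of dimension $j$ has a residue field with $\cd_l\le d+q+j$. So this complex is acyclic by Proposition \ref{p1}, \eqref{eqbloch} and Lemma \ref{l1} a). Hence the total complex is acyclic.

For fixed $m\ge 1$ we get $\tilde z_{-q}(W\times Y^m/Y^m)$. All residue fields of $Y^m$ kill $s$, so this complex is acyclic by Lemma \ref{l1} a) and b). Therefore the part $m=0$, which is $\tilde z_{-q}(W/E)$, is acyclic.
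\end{proof}

\begin{prop}\label{p2} Let $V\to U$ be as in Lemma \ref{l3}, with $U$ projective. Then $N(V/U)\in\sG_d$.
\end{prop}

\begin{proof} Since $k(U)$ contains $\mu_l$ and $U$ is normal, so do all residue fields of $U$. Let $\cd_l F\le d+q$, and let $u$ be a point of $U_F$ of dimension $j$. By Lemma \ref{l3}, applied to the image of $u$ in $U$, the fibre $V_u$ satisfies the hypothesis of Lemma \ref{l4}. As $\cd_l F(u)\le d+q+j$, the complex $\tilde z_{-q-j}(V_u/u)$ is acyclic. We conclude by Lemma \ref{l1} a) and \eqref{eqbloch}.
\end{proof}

\section{The vanishing theorem}\label{s5}

\subsection{Proof of Theorem \ref{t2}} We argue by induction on $d$, starting from Proposition \ref{p0}. Let $d\ge 1$ and assume that $\sN_{d-1}=\sG_{d-1}$. Say that a motive $M$ is \emph{$m$-good} if
\[H_i(F,M\tw{q})=0\quad\text{whenever } i\le m,\ q\ge 0 \text{ and } \cd_l F\le d+q.\]

We show by induction on $m$ that all connective objects of $\sN_d$ are $m$-good. This will place them in $\sG_d$. The theorem follows, since any $M\in\sN_d$ is the homotopy colimit of its truncations which are bounded below.

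The case $m=-1$ is clear. Assume the case $m-1$. For a connective $M\in\sN_d$ we then have:
\begin{itemize}
\item[(A)] if $h_0(M)$ is $m$-good, so is $M$;
\item[(B)] if $M$ is $m$-good, so is every quotient $\sF$ of $h_0(M)$.
\end{itemize}
Indeed, in (A) the fibre of $M\to h_0(M)$ is of the form $M'[1]$, with $M'$ connective and in $\sN_d$. In (B), the fibre of $M\to\sF$ is connective and in $\sN_d$. By (A), it remains to treat sheaves.

1) \emph{Birational sheaves.} Let $\sF\in\sN_d$ be birational. The $m$-good sheaves of $\sN_d$ are stable under direct sums and extensions, and under quotients by (B). So $\sF$ has a largest $m$-good subsheaf. Dividing by it, we may assume that $\sF$ has no nonzero $m$-good subsheaf; it is still birational by (S2). We must show that $\sF=0$.

If not, choose $K$, $Y$ and $x$ as in Lemma \ref{l2}. By resolution of singularities, there is a morphism $V\to U$ of smooth projective connected $k$-varieties with $k(U)=K$ and generic fibre $Y$. As $\sF$ is birational, $x$ belongs to $\sF(U)$. It defines a nonzero morphism $h_0(U)\to\sF$, whose restriction to $h_0(V)$ is $0$ by (S1). By \eqref{eqh0}, the image of this morphism is a quotient of $h_0(N(V/U))$. By Proposition \ref{p2} and (B), it is $m$-good. This is a contradiction.

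2) \emph{All sheaves.} Let $\sF\in\sN_d$. By \eqref{eqshift} and the induction on $d$, we have $\sF_{-1}\tw{1}\in\sG_d$. Hence $\nu\sF$ is a connective object of $\sN_d$. The sheaf $h_0(\nu\sF)$ is birational, so $\nu\sF$ is $m$-good by 1) and (A). The triangle of (S3) now shows that $\sF$ is $m$-good.\qed

\subsection{Proof of Corollary \ref{c1}} If $f$ is a $d$-equivalence, the cone of $h_0(X)\to h_0(Y)$ lies in $\sN_d$. Theorem \ref{t2} and (S4) give the bijectivity in degree $q$. For surjectivity, apply Theorem \ref{t2} to the cokernel, and use that $\sF\mapsto h_0(\sF\tw{q})$ is right exact.

Conversely, by (S2), the $q$-fold contraction of $h_0(h_0(X)\tw{q})\to h_0(h_0(Y)\tw{q})$ is $h_0(X)\to h_0(Y)$. If the kernel (resp. cokernel) of the former lies in $\sN_{d+q}$, that of the latter lies in $\sN_d$ by \eqref{eqshift}.\qed

\section{Fibrations}\label{s6}

In this section $d\ge 1$. We lift rational equivalences by writing functions on curves as norms. This method is classical: see \cite{ctsk} and \cite[\S 2]{witt}. The new point is Lemma \ref{l6}, which removes the need for any assumption on the degenerate fibres.

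\subsection{Two local lemmas}

\begin{lemma}\label{l5} Let $\sV$ be smooth and projective over a discrete valuation ring $\sO\supset\Q$. If its generic fibre is $d$-trivial, so is its special fibre $\sV_0$.
\end{lemma}

\begin{proof} Write $\hat\sO=\kappa[[t]]$, and let $E/\kappa$ satisfy $\cd_l E\le d$. The field $E'=\bigcup_m E((t^{1/m}))$ has the same absolute Galois group as $E$. Hence the degree $CH_0(\sV_{E'})\to\Lambda$ is bijective. The specialisation map $CH_0(\sV_{E'})\to CH_0((\sV_0)_E)$ \cite[\S 20.3]{fulton} preserves degrees, and it is onto by Hensel's lemma.
\end{proof}

Let $\sV$ be any projective scheme over an excellent discrete valuation ring, with fraction field $K$ and valuation $v$. There is a residue map
\[\partial:A_0(\sV_K,K_1)\to CH_0(\sV_0),\]
which sends $a\in K(x)^*$ to its divisor on the closure of $x$ \cite{kato}. It commutes with completion, and $\deg\circ\partial=v\circ N_1$.

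\begin{lemma}\label{l6} Let $\sV$ be projective over $\kappa[[t]]$, where $\cd_l\kappa\le d$. Assume that its generic fibre $\sV_K$ is smooth and $d$-trivial. If $\theta\in A_0(\sV_K,K_1)$ and $v(N_1\theta)=0$, then $\partial\theta=0$.
\end{lemma}

\begin{proof} Let $B\subseteq A_0(\sV_K,K_1)$ be generated by the units of the valuation rings of the fields $K(x)$, for $x$ a closed point. Clearly $\partial B=0$. Since $\cd_l K\le d+1$, the map $N_1$ is injective by Corollary \ref{c1}. So it suffices to show that $N_1(B)$ contains all units of $\kappa[[t]]$. It contains the principal units, as they form a divisible group. It remains to treat $\kappa^*$.

Choose a regular projective model of $\sV_K$ whose special fibre $\sum m_iD_i$ has strict normal crossings. Let $W$ be the disjoint union of those $D_i$ for which $l\nmid m_i$. We claim that, for any extension $\kappa'/\kappa$,
\begin{equation}\label{eqW}
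\sV_K\text{ is isotropic over }\kappa'((t))\iff W\text{ is isotropic over }\kappa'.
\end{equation}
The model stays regular over $\kappa'[[t]]$. A closed point of the generic fibre with closure $Z$ has degree $\sum m_i\deg(Z\cdot D_i)$, which gives $\Rightarrow$. Conversely, if $D_i$ is isotropic, the moving lemma provides a closed point $w\in D_i$ of degree prime to $l$ lying on no other component. A regular curve transverse to $D_i$ at $w$ gives a closed point of the generic fibre of degree $m_i\deg w$. This proves \eqref{eqW}.

If $\cd_l\kappa'\le d-1$, the left side of \eqref{eqW} holds, so $W$ is isotropic over $\kappa'$. By Corollary \ref{c1}, applied to $W$ with $d-1$ and $q=1$, the group $\kappa^*\otimes\Lambda$ is generated by the norms $N_{\kappa(w)/\kappa}(a)$, for $w$ a closed point of $W$ and $a\in\kappa(w)^*$. By \eqref{eqW}, $\sV_K$ has a point over an extension $L$ of $\kappa(w)((t))$ of degree $m$ prime to $l$. Pushing forward the unit $a\in L^*$, we get an element of $B$ with norm $N_{\kappa(w)/\kappa}(a)^m$.
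\end{proof}

\subsection{Proof of Theorem \ref{t3}} Let $f:X\to Y$ be the morphism, and let $Y^0\subseteq Y$ be a dense open subset over which $f$ is smooth. Any point of $Y^0$ is reached from the generic point through a chain of discrete valuation rings, given by a regular system of parameters. By Lemma \ref{l5}, all fibres over $Y^0$ are $d$-trivial. This remains true after extending scalars to a field $F$ with $\cd_l F\le d$, over which we now work.

For a closed point $y\in Y^0$, the group $CH_0(X_y)$ contains a unique class of degree $1$ over $F(y)$. Let $\sigma(y)$ be its image in $CH_0(X)$. We get a homomorphism
\[\sigma:Z_0(Y^0)\to CH_0(X).\]
By the moving lemma, $\sigma$ is onto, and so is $f_*\sigma$, which is the natural map $Z_0(Y^0)\to CH_0(Y)$. It remains to show that $\sigma$ vanishes on $\Ker f_*\sigma$.

We use the moving lemma for rational equivalences on a smooth projective variety \cite[Part I, Ch. II, \S 3.5]{levine}. It shows that $\Ker f_*\sigma$ is generated by cycles $\phi_*\dv(g)$ of the following kind: $\phi:C\to Y$ is a morphism from a smooth projective connected curve whose image meets $Y^0$, and $g\in F(C)^*$ has its zeros and poles in $\phi^{-1}(Y^0)$.

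Put $K=F(C)$. The generic fibre $X_K$ of $X\times_YC\to C$ is $d$-trivial, and $\cd_l K\le d+1$. By Corollary \ref{c1}, $g=N_1\theta$ for some $\theta\in A_0(X_K,K_1)$. The sum over the closed points $c\in C$ of the residues $\partial_c\theta\in CH_0(X_c)$ is $0$ in $CH_0(X\times_YC)$, hence in $CH_0(X)$.

If $\phi(c)\in Y^0$, then $\partial_c\theta$ has degree $v_c(g)$ over $F(c)$, so its image in $CH_0(X)$ is $v_c(g)\sigma(\phi_*c)$. If $\phi(c)\notin Y^0$, then $v_c(g)=0$, and $\partial_c\theta=0$ by Lemma \ref{l6} applied over $\hat\sO_{C,c}$. Adding up, we find $\sigma(\phi_*\dv(g))=0$.\qed

\section{Homogeneous spaces}\label{s7}

The group $CH_0$ is a birational invariant of smooth projective varieties. By choosing smooth projective models, we may therefore speak of $d$-triviality for any smooth connected variety, and apply Theorem \ref{t3} to any dominant morphism between such varieties.

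\begin{prop}\label{p3} Every homogeneous space $Z$ of a connected linear group $G$ is $1$-trivial.
\end{prop}

\begin{proof} It suffices to show that the degree is bijective over any $l$-special field $F$ with $\cd F\le 1$. By Springer's theorem \cite[III.2.4]{serre}, $Z(F)\neq\emptyset$. So $Z=G/H$ over $F$, and the degree is onto. We proceed in four steps.

1) \emph{Connected stabilisers.} Let $E/F$ be finite. By Steinberg's theorem \cite[III.2.3]{serre}, $H^1(E,H)=1$, so $G(E)\to Z(E)$ is onto. Moreover $G_E$ has a Borel subgroup. Its big cell $\Omega$ is the product of a torus $T$ and an affine space, and $G(E)=\Omega(E)\Omega(E)$ by density. By \cite{cts}, $T(E)/R$ is the $H^1$ of a torus, hence is trivial. So all points of $Z(E)$ are $R$-equivalent.

It follows that, on a smooth compactification, every closed point of $Z$ is rationally equivalent to a multiple of the base point. We conclude by the moving lemma. Thus the proposition holds over any base field when the geometric stabilisers are connected, and in particular for torsors.

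2) \emph{Change of group.} Embed $H$ in some $GL_n$ and put $B_H=GL_n/H$. The projections from $(G\times GL_n)/H$ to $G/H$ and to $B_H$ are torsors under $GL_n$ and $G$ respectively. By 1) and Theorem \ref{t3}, they are $1$-equivalences. So the assertion over $F$ only depends on $H$.

If $H$ has order $l$, then $H\simeq\mu_l$ because $F$ is $l$-special, and we may take $B_H=\G_m$. Thus the proposition holds over any base field when the geometric stabilisers have order $l$.

3) \emph{Dévissage.} Let $H'$ be a normal subgroup of $H$, and embed $H''=H/H'$ in $GL_m$. The generic fibre of
\[(GL_n\times GL_m)/H\to B_{H''}\]
is a homogeneous space of $GL_n$ with geometric stabiliser $H'$. If $H'$ is connected or of order $l$, this morphism is a $1$-equivalence by 1), 2) and Theorem \ref{t3}, and we may replace $H$ by $H''$. Taking for $H'$ the identity component, we reduce to the case where $H$ is finite.

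4) \emph{Finite stabilisers.} The number of Sylow $l$-subgroups of $H(\bar F)$ is prime to $l$. So one of them, say $H_1$, is stable under the Galois group. The morphism $B_{H_1}\to B_H$ is finite of degree prime to $l$, hence induces a surjection on $CH_0$ of smooth projective models. We may therefore assume that $H$ is an $l$-group.

If $H\ne 1$, the Galois group, being pro-$l$, fixes an element of order $l$ in the centre of $H$. We conclude by 3) and induction on the order of $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}] Part a) is a special case of b), and b) can be checked after localising at each prime $l$. By Proposition \ref{p3} and Theorem \ref{t3}, $f$ is a $1$-equivalence. Now apply Corollary \ref{c1}.
\end{proof}

\section{Complements}\label{s8}

\subsection{Simply connected groups} Here one gains a further dimension. The surjectivity in the next statement is an instance of the higher Serre conjecture II of \cite{ila2}.

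\begin{cor}\label{c2} Let $f:X\to Y$ be a dominant morphism of smooth projective connected $F$-varieties. Suppose that its generic fibre is birational to a torsor under a group $G$ which is either $SL_1(A)$ for a central simple algebra $A$, or quasi-split semisimple simply connected without factor $E_8$. If $\cd_l F\le q+2$, then $A_0(X,K_q)\iso A_0(Y,K_q)$.
\end{cor}

\begin{proof} Let $E$ be an extension of $F(Y)$ with $\cd E\le 2$. We claim that $H^1(E,G)=1$ and $G(E)/R=1$.

For $SL_1(A)$, these sets are the cokernel and (by Voskresenskii's theorem) the kernel of the reduced norm $K_1(A_E)\to E^*$. Their vanishing is due to Suslin and Yanchevskii; by \cite{ms92}, it is also Theorem \ref{t1} a) for the Severi-Brauer variety of $A_E$ and $q=1$. In the quasi-split case, the first claim is a known case of Serre's conjecture II \cite{gille}. The second holds because the maximal torus of a Borel subgroup is quasi-trivial.

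As in step 1) of the proof of Proposition \ref{p3}, it follows that $G$-torsors are $2$-trivial. Apply Theorem \ref{t3} and Corollary \ref{c1}.
\end{proof}

\subsection{Kato homology} The following result uses Theorem \ref{t2} in all degrees.

\begin{cor}\label{c3} Let $X$ be a projective homogeneous variety of dimension $n$ under a connected linear group over $F$. Let $c\ge 1$ be such that $\cd_l F\le c$. Then
\[H^i_{\rm Zar}(X,\sH^{n+c})=0\ \text{ for } i<n,\qquad H^n_{\rm Zar}(X,\sH^{n+c})\iso H^c(F,\mu_l^{\otimes c}).\]
\end{cor}

\begin{proof} By transfers we may assume that $\mu_l\subset F$. By \eqref{eqBL}, $\sH^c[-c]$ is then the cone of the Bott map $\Z/l(c-1)\to\Z/l(c)$. In particular $\sH^c\tw{j}\simeq\sH^{c+j}$ for $j\ge 0$. By duality,
\[H_i(F,M(X)\otimes\sH^c)=H^{n-i}_{\rm Zar}(X,\sH^{n+c}).\]
This formula holds for any smooth projective variety, and with $c+1$ in place of $c$ its right side is $0$. Hence $H_*(F,P\tw{1}\otimes\sH^c)=0$ for every effective $P$, and we may replace $M(X)$ by $\nu M(X)$.

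Let $C$ be the cone of $\nu M(X)\to\Lambda$. Over a field of cohomological dimension $\le 1$, $X$ has a point and is therefore rational. The functor $\nu$ commutes with field extensions, and it inverts dense open immersions by the Gysin triangles. So $C\in\sN_1$. By Theorem \ref{t2}, $H_*(F,C(c-1))=H_*(F,C(c))=0$. Thus $H_*(F,C\otimes\sH^c)=0$, which is the assertion.
\end{proof}

\subsection{Limits}

\begin{rques}\label{r1} a) Injectivity in Theorem \ref{t1} a) fails for $\cd F=q+2$, for every $q$. Let $X$ be a smooth compactification of the norm one torus of a biquadratic extension of a $p$-adic field. Its rational points are not all Brauer equivalent \cite{cts}, so for $l=2$ the sheaf $\Ker N_0$ is not in $\sN_2$. As in the proof of Corollary \ref{c1}, the sheaf $\Ker N_q$ is then not in $\sN_{q+2}$.\\
b) Theorem \ref{t1} a) does not extend to all rationally connected varieties: some cubic surfaces over fields of cohomological dimension $1$ have no zero-cycle of degree $1$ \cite{ctm}.\\
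c) For a central simple algebra $A$, let $\Lambda_A\subseteq\Lambda$ be the sheaf whose value on $E$ is $\operatorname{ind}(A_E)\Lambda$. By (S4) and \cite{ms92},
\[SK_1(A_F)\otimes\Lambda=H_1(F,(\Lambda/\Lambda_A)\tw{1}).\]
The sheaf $\Lambda/\Lambda_A$ lies in $\sN_1$, but in general not in $\sN_2$. So Theorem \ref{t2} stops one dimension short of Suslin's conjecture.\\
d) Characteristic $0$ is used for resolution of singularities, for the results on norm varieties, and in the arguments with power series. We have not treated positive characteristic.
\end{rques}

\end{document}
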